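# The computational threshold of Gaussian compressed sensing: no efficient decoder beats ℓ₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k=N^\theta$ with $0<\theta<1$. From $(2e+o(1))\,k\log(N/k)$ Gaussian measurements, $\ell_1$ minimization recovers all $k$-sparse vectors in $\mathbb R^N$, robustly to noise. Global minimizers of nonconvex penalties need fewer measurements by an arbitrarily large factor. Assuming the hypergraph planted clique conjecture, we prove that no polynomial-time decoder improves even the constant $2e$. Likewise, the constant $2$ is optimal for recovering a fixed vector with exponentially small failure probability. Both bounds hold for signals with entries in $\{0,\pm1\}$, for approximate recovery, and at every fixed positive noise level. The proof is an average-case reduction.

## 1. Introduction

Tran and Webster [19] showed that a broad class of concave symmetric penalties is at least as good as $\ell_1$ for uniform sparse recovery. They asked whether the advantage survives noise, and how it is reflected in sample complexity. Behind this lies a question posed by Donoho and Tanner [7, §1.1.2]: how many measurements are needed for *computationally tractable* recovery?

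We answer this question for noise-robust recovery from Gaussian matrices. The answer includes the leading constant, and it rests on a standard hardness conjecture.

### 1.1 Setting

Fix $\theta\in(0,1)$ and $c>0$, and let $N\to\infty$ with
$$k=\lfloor N^\theta\rfloor,\qquad L=\log(N/k),\qquad m=\lfloor ckL\rfloor .$$
A *standard Gaussian* array has independent $\mathcal N(0,1)$ entries. Let $\mathbb G$ be the standard Gaussian law on $\mathbb R^{m\times N}$. We write $\|\cdot\|$ for the Euclidean or operator norm. Let $\mathcal X$ be the set of vectors in $\{0,\pm1\}^N$ with exactly $k$ nonzero entries.

A possibly randomized decoder $\mathcal D$ *recovers $x\in\mathcal X$ from $A$ at noise level $\varepsilon$* if, for every $y$ with $\|y-Ax\|\le\varepsilon\sqrt{mk}$,
$$\|\mathcal D(A,y)-x\|\le \sqrt k/10$$
holds with probability at least $1/2$ over the coins of $\mathcal D$. Since $\|Ax\|$ is typically about $\sqrt{mk}$, the parameter $\varepsilon$ is a relative noise level.

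- $\mathcal D$ has a **uniform guarantee** if, for some fixed $\varepsilon>0$, with probability $1-o(1)$ over $A\sim\mathbb G$ it recovers every $x\in\mathcal X$.
- $\mathcal D$ has a **pointwise guarantee** if, for some fixed $\varepsilon,\gamma>0$ and all large $N$, it recovers each $x\in\mathcal X$ with probability at least $1-e^{-\gamma m}$ over $A\sim\mathbb G$.

Any error bound of the usual form $\|\hat x-x\|\le C\,(\text{noise bound})/\sqrt m$ gives recovery in this sense, whatever the constant $C$.

Our hardness assumption concerns a random $t$-uniform hypergraph on $n$ vertices. Under the null law, each hyperedge is present independently with probability $1/2$. Under the planted law, a uniformly random set $K$ of $\lfloor n^{1/2-\tau}\rfloor$ vertices is then made into a clique.

**Hypergraph planted clique (HPC) conjecture** [21, 15, 2]. *For all fixed $t\ge3$ and $\tau\in(0,1/2)$, no randomized polynomial-time test distinguishes these two laws with error probability tending to $0$.*

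This is a weak form of Conjecture 1 in [15], which reviews the evidence for it. It is different from the worst-case Hyperclique Hypothesis for cliques of constant size, which was refuted in [8]. As is customary in reductions to Gaussian models, algorithms may compute with real numbers and sample Gaussians.

### 1.2 Results

**Theorem 1 (main result).** *Assume the HPC conjecture, and fix any $\theta\in(0,1)$.*

*(a) If $c<2e$, no polynomial-time decoder has a uniform guarantee.*

*(b) If $c<2$, no polynomial-time decoder has a pointwise guarantee.*

The reduction behind the theorem is unconditional. In case (a), it turns a decoder that works for a fraction $p$ of matrices into an HPC test with false-positive probability $o(1)$ and power at least $p-o(1)$.

The matching upper bounds are essentially known [7, 5, 18, 6]. Section 5 gives a short proof in the form we need. Let $P_k(z)$ be the sum of the $N-k$ smallest values of $|z_i|$. This is a sorted $\ell_1$ penalty, and it belongs to the class studied in [19].

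**Theorem 2.** *Consider minimizing a penalty over $\{z:\|Az-y\|\le\varepsilon\sqrt{mk}\}$, for a sufficiently small fixed $\varepsilon$.*

*(a) The penalty $\|z\|_1$ has a uniform guarantee if $c>2e$, and a pointwise guarantee if $c>2$.*

*(b) The penalty $P_k$ has both guarantees for every $c>0$.*

The critical values of $m/(k\log(N/k))$ are therefore as follows.

| Decoder | Uniform | Pointwise |
|---|---|---|
| Global minimizer of $P_k$ | $0$ | $0$ |
| Best polynomial-time decoder (under HPC) | $2e$ | $2$ |

The second row is attained by $\ell_1$. So nonconvexity saves an unbounded factor in sample complexity, even with noise, but no efficient method realizes any of this saving at leading order. This covers reweighted $\ell_1$, difference-of-convex iterations, message passing and every other polynomial-time scheme.

### 1.3 Previous work

Donoho and Tanner [7] found the constants $2$ and $2e$ for $\ell_1$. Chartrand and Staneva [6] showed that for global $\ell_p$ minimizers the coefficient of $k\log(N/k)$ vanishes as $p\to0$. When $k$ is proportional to $N$, reweighted $\ell_1$ improves the pointwise threshold for some signal distributions [14].

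For i.i.d. Gaussian matrices, the evidence for a computational barrier has concerned restricted classes of algorithms. Gamarnik and Zadik [9] proved an overlap gap property at the scale $k\log N$. Bandeira et al. [1] found the sharp low-degree threshold of an associated detection problem; its constant tends to $2$ as $\theta\to0$.

Reductions, which apply to all efficient algorithms, were known for other problems:

- ill-conditioned or correlated designs [22, 12, 4, 13];
- a regime in which the signal is not identifiable [12];
- mixed or corrupted regression [2].

To my knowledge, Theorem 1 is the first reduction-based lower bound of order $k\log(N/k)$ for ordinary Gaussian compressed sensing at arbitrarily small noise levels. I also know of no earlier evidence that $2e$ is a barrier for anything other than $\ell_1$.

### 1.4 Idea of the proof

The following heuristic explains the constant $2e$. A Gaussian matrix should admit some $x\in\mathcal X$ with $\|Ax\|^2\approx\lambda mk$ when $\frac m2(\lambda-1-\log\lambda)<kL$. The columns in the support of $x$ then have inner product about $\sqrt{\lambda m/k}$ with the direction of $Ax$. They are lost among the other columns when $\lambda m<2kL$. At $\lambda=1/e$, both conditions read $m<2ekL$.

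The reduction builds such an instance in two stages.

First, it turns a hypergraph into a matrix $B$ with slightly more than $k$ columns, of which an unknown $k$ nearly sum to zero. This is sparse PCA with a negative spike close to $-1$. The works [4, 13] assume such a problem is hard, and the known reduction [2] produces only spikes of size $o(1)$. We obtain an approximate version from HPC. The idea is to generate the columns in blocks, each with a hidden drift that cancels part of the running sum, as in a Brownian bridge.

Second, the reduction adds a known vector to every column of $B$ and hides the result among fresh Gaussian columns. For $c<2e$, the resulting matrix is standard Gaussian up to $o(1)$ in total variation. Yet we know an approximate measurement of the unknown sparse vector.

## 2. The reduction

Fix $\eta\in(0,1/2]$. For $S\subseteq[d]$ with $|S|=k$, put
$$\Sigma^0=I-\frac{1-\eta}{k}\mathbf 1_S\mathbf 1_S^{\mathsf T}.$$
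Call a $d\times d$ covariance matrix $\Sigma$ a **$(\delta,M)$-spike on $S$** if
$$\|\Sigma-\Sigma^0\|_F\le\delta\qquad\text{and}\qquad \max_{i,j}|(\Sigma-I)_{ij}|\le M/k .$$

**Proposition 3 (generating a spike).** *For every $\beta\in(0,1)$ there is $M$ such that the following holds for every $\delta>0$. There are constants $t,\tau$, a polynomially bounded $N=N(n)\to\infty$, and a dimension $d$ with $k\le d\le ke^{\beta L}$. There is also a randomized polynomial-time map from $t$-uniform hypergraphs on $n$ vertices to pairs $(B,R)$, where $B\in\mathbb R^{m\times d}$ and $R$ is auxiliary data.*

*Under the planted law, with probability $1-o(1)$ the pair $(K,R)$ determines a set $S$ and a $(\delta,M)$-spike $\Sigma$ on $S$ such that:*

*(i) Given $(K,R)$, the law of $B$ is within $o(1)$ in total variation of $m$ independent $\mathcal N(0,\Sigma)$ rows.*

*(ii) From $R$ and any $z$ with $\|z-\mathbf 1_S\|\le\sqrt k/10$, one can compute $O(1)$ vertex sets in polynomial time. One of them has at least $n^{1/4}$ vertices, of which at least $90\%$ lie in $K$.*

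**The embedding.** Given $B\in\mathbb R^{m\times d}$ and $\lambda\in(0,1]$, independently draw $g\sim\mathcal N(0,I_m)$, a uniform injection $\pi:[d]\to[N]$, and uniform signs $\sigma\in\{\pm1\}^d$. Put
$$X=B+\sqrt{\lambda/k}\;g\mathbf 1^{\mathsf T}.$$
Let column $\pi(i)$ of $A\in\mathbb R^{m\times N}$ be $\sigma_i$ times column $i$ of $X$. Fill the other columns with fresh standard Gaussians. Define
$$y=\sqrt{\lambda k}\,g,\qquad x=\sum_{i\in S}\sigma_i\mathbf e_{\pi(i)}\in\mathcal X .$$
The pair $(A,y)$ is computed without knowing $S$, and
$$Ax-y=B\mathbf 1_S. \tag{1}$$

**Proposition 4 (hiding a spike).** *Let $B$ have independent $\mathcal N(0,\Sigma)$ rows, where $\Sigma$ is a $(\delta,M)$-spike on $S$ and $k\le d\le ke^{\beta L}$.*

*(a) Let $c<2e$ and $\lambda=1/e$. There is $\beta\in(0,1)$ such that for every $M$ there is $\delta\in(0,\eta/2]$ for which the law of $A$ is within $o(1)$ of $\mathbb G$ in total variation.*

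*(b) Let $c<2$, $\lambda=1-\eta$ and $\gamma>0$. There are $\beta\in(0,1)$ and $\delta\in(0,\eta/2]$, independent of $M$, such that $\Pr(A\in\mathcal B_x)=o(1)$ for every family of sets $(\mathcal B_{x'})_{x'\in\mathcal X}$ with $\mathbb G(\mathcal B_{x'})\le e^{-\gamma m}$.*

*The $o(1)$ terms are uniform in $d$, $S$ and $\Sigma$.*

**Proof of Theorem 1.** Suppose a polynomial-time decoder $\mathcal D$ has the guarantee in question at noise level $\varepsilon\le1$. Set $\eta=\varepsilon^2/2$. Choose the remaining constants in this order: $\lambda,\beta$ from Proposition 4; $M$ from Proposition 3; $\delta$ from Proposition 4; and $t,\tau$ from Proposition 3.

Let $\ell=\lceil3\log_2n\rceil$. Given a hypergraph, run the following test.

1. Compute $(B,R)$ and then $(A,y)$.
2. Run $\mathcal D(A,y)$ independently $n$ times. For each output $\hat x$, set $z_i=\sigma_i\hat x_{\pi(i)}$ and compute the vertex sets of Proposition 3(ii).
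3. From each of these sets with at least $\ell$ elements, draw $n^4$ random $\ell$-subsets. Accept if one of them is a clique.

Under the null law, the probability that any $\ell$-clique exists is at most $n^\ell2^{-\binom\ell t}=o(1)$.

Under the planted law, condition on a pair $(K,R)$ as in Proposition 3. At a cost of $o(1)$, assume that $B$ has independent $\mathcal N(0,\Sigma)$ rows. Then $B\mathbf 1_S$ has independent centered Gaussian entries of variance at most $(\eta+\delta)k\le\frac34\varepsilon^2k$. By (1), $\|y-Ax\|\le\varepsilon\sqrt{mk}$ with probability $1-o(1)$.

By Proposition 4, with probability $1-o(1)$ the matrix $A$ is one from which $\mathcal D$ recovers $x$. In case (b), we take $\mathcal B_{x'}$ to be the set of matrices on which $\mathcal D$ fails for $x'$. In case (a), a decoder that works for a fraction $p$ of matrices gives probability $p-o(1)$ instead.

On these events, except with probability $2^{-n}$, some run gives $\|z-\mathbf 1_S\|\le\|\hat x-x\|\le\sqrt k/10$. A random $\ell$-subset of the set provided by Proposition 3(ii) lies in $K$ with probability at least $2^{-\ell}\ge1/(2n^3)$. So the test accepts with probability $1-o(1)$, contradicting the HPC conjecture. ∎

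## 3. Generating a spike: proof of Proposition 3

### 3.1 A negative spike from drifts

Our construction can shift the mean of a hidden Gaussian coordinate, but it cannot lower its conditional variance. The next lemma shows that shifts nearly suffice.

**Lemma 5.** *For every $r$ there are numbers $\ell_{ij}$, $1\le i<j\le r$, with the following property. If $\zeta_1,\dots,\zeta_r$ are independent standard normals and*
$$u_j=\sum_{i<j}\ell_{ij}u_i+\zeta_j,$$
*then $u$ has covariance*
$$\Psi=I-\frac{1-\eta}{r}\mathbf 1\mathbf 1^{\mathsf T}+\Delta,\qquad\text{with}\qquad \|\Delta\|_F\le\frac2{\eta\sqrt r},\quad \max_{i,j}|(\Psi-I)_{ij}|\le\frac1{\eta r}.$$

*Proof.* Suppose the covariance $\Psi_{<j}$ of $(u_1,\dots,u_{j-1})$ has off-diagonal entries $-(1-\eta)/r$ and diagonal entries at least $1$. Then $\Psi_{<j}\succeq\eta I$.

Let $w=-\frac{1-\eta}r\mathbf 1\in\mathbb R^{j-1}$, and take $(\ell_{ij})_{i<j}=\Psi_{<j}^{-1}w$. Then $\operatorname{Cov}(u_i,u_j)=-(1-\eta)/r$ for $i<j$, and
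$$\operatorname{Var}u_j=1+w^{\mathsf T}\Psi_{<j}^{-1}w\in[1,\,1+1/(\eta r)].$$
By induction, $\Delta$ is diagonal with entries in $[0,2/(\eta r)]$, and both bounds follow. ∎

### 3.2 Parameters

Fix an integer $b\ge\max\{2,\theta/(\beta(1-\theta))\}$ and put $M=2(2b+2)^2/\eta$. This does not depend on $\delta$.

Given $\delta$, fix $r\ge2$ with $2/(\eta\sqrt r)\le\delta/2$. Set
$$a=b(r+2),\qquad a_j=a+j\ \ (1\le j\le r),\qquad t=\sum_ja_j,\qquad \tau=\frac1{10t}.$$
Let $q=\lfloor n/t\rfloor$ and $N=\lceil q^{a/\theta}\rceil$, so that $k=q^a$. Finally put
$$n_j=q^{a_j},\qquad d_0=q^{a+r+1},\qquad d=rd_0,\qquad \rho=\frac kd=\frac1{rq^{r+1}} .$$
For large $n$ we have $d/k\le q^{r+2}\le e^{\beta L}$ and $m\le n_j\le d_0/q$.

Choose $t$ disjoint parts of $q$ vertices each, and assign $a_j$ of them to *level* $j$. Let $I_j$ be the Cartesian product of the parts of level $j$, so $|I_j|=n_j$. Let $K_j\subseteq I_j$ consist of the tuples of clique vertices.

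Let $\kappa=\Theta(q^{1/2-\tau})$ be the expected number of clique vertices in one part. By Chebyshev's inequality, with probability $1-o(1)$ every part contains $(1+o(1))\kappa$ of them. Condition on such a $K$, and put $v_j=\mathbf 1_{K_j}/\sqrt{|K_j|}$.

### 3.3 Step 1: Gaussian matrices linking the levels

This step uses rejection kernels and Gaussian cloning, as in [16, 3].

Let $\mu=1/\log n$. Transform a bit as follows. Draw $\zeta\sim\mathcal N(0,1)$ and a coin that equals $1$ with probability $\min\{1,\frac12e^{\mu\zeta-\mu^2/2}\}$. Repeat until the coin equals the bit, at most $n$ times, and output $\zeta$.

The truncation at $1$ is inactive for $\zeta\le\frac12\log n$. Hence the bit $1$ becomes $\mathcal N(\mu,1)$ and a fair bit becomes $\mathcal N(0,1)$, each up to $e^{-\Omega(\log^2n)}$ in total variation.

Apply this to the hyperedges having one vertex in each part. Up to $o(1)$ in total variation, the result is a tensor on $I_1\times\dots\times I_r$ equal to $\mu\,\mathbf 1_{K_1}\otimes\dots\otimes\mathbf 1_{K_r}$ plus standard Gaussian noise.

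Mix this tensor with $\binom r2-1$ fresh noise tensors, using an orthogonal matrix with constant positive first column. This gives $\binom r2$ independent copies with $\mu$ replaced by $\mu\binom r2^{-1/2}$. For each pair $i<j$, take one copy and contract every other level $l$ against the unit vector $\mathbf 1/\sqrt{n_l}$. We obtain
$$T_{ij}=\nu'_{ij}\,v_iv_j^{\mathsf T}+Z_{ij}\in\mathbb R^{n_i\times n_j},$$
where the $Z_{ij}$ are independent and standard Gaussian. Here $\nu'_{ij}=(1+o(1))\nu_{ij}$, and the known numbers $\nu_{ij}>0$ satisfy
$$\nu_{ij}^2=\mu^2\binom r2^{-1}\kappa^{a_i+a_j}\Big(\frac{\kappa^2}q\Big)^{t-a_i-a_j}\ \ge\ q^{(a_i+a_j)/2-2t\tau-o(1)}\ \ge\ n_i\,q^{1/4}. \tag{2}$$
The last inequality uses $a_j\ge a_i+1$. This is why the levels have increasing sizes.

### 3.4 Step 2: running the recursion on the hidden coordinates

For $j=1,\dots,r$, draw a fresh standard Gaussian $G_j\in\mathbb R^{m\times n_j}$ and set
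$$C_j=I_m-\sum_{i<j}\frac{\ell_{ij}^2}{\nu_{ij}^2}Y_iY_i^{\mathsf T},\qquad Y_j=\sum_{i<j}\frac{\ell_{ij}}{\nu_{ij}}Y_iT_{ij}+C_j^{1/2}G_j .$$
If some $C_j$ is not positive semidefinite, abort and output $B=0$.

The matrices $Z_{ij}$ with $i<j$ were not used in $Y_1,\dots,Y_{j-1}$. So, given these earlier blocks and no abort,
$$G_j'=\sum_{i<j}\frac{\ell_{ij}}{\nu_{ij}}Y_iZ_{ij}+C_j^{1/2}G_j$$
has independent centered Gaussian columns with covariance exactly $I_m$. Until it aborts, the process can therefore be coupled with the ideal process
$$Y_j=\Big(\sum_{i<j}\ell'_{ij}\,Y_iv_i\Big)v_j^{\mathsf T}+G'_j,\qquad \ell'_{ij}=\ell_{ij}\frac{\nu'_{ij}}{\nu_{ij}}=\ell_{ij}+o(1),$$
in which the $G_j'$ are independent and standard Gaussian.

In the ideal process, the rows of $Y=[Y_1\,\cdots\,Y_r]$ are independent. In each row, the components along $v_1,\dots,v_r$ follow the recursion of Lemma 5 with coefficients $\ell'_{ij}$. The orthogonal components are standard Gaussian and independent of these. Hence each row is centered Gaussian with covariance
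$$I+V(\Psi'-I)V^{\mathsf T},\qquad \Psi'=\Psi+o(1), \tag{3}$$
where $V$ is block diagonal with blocks $v_1,\dots,v_r$.

This covariance has bounded norm and $m\le n_i$. So with probability $1-o(1)$, $\|Y_i\|^2=O(n_i)$ for all $i$. By (2), we then have $\|I-C_j\|=O(q^{-1/4})$ for all $j$. Thus the abort probability is $o(1)$.

### 3.5 Step 3: spreading the hidden vectors

We now map each $v_j$ to a nearly flat vector with about $k/r$ large coordinates. The map is a variant of the Bernoulli rotations of [2].

Let $p_j=\lceil\rho n_j/\kappa^{a_j}\rceil/n_j$. For large $n$ we have $n_j/\kappa^{a_j}\ge q^{a/2}\ge q^{r+2}$. So the rounded quantity tends to infinity, and
$$\rho_j:=p_j|K_j|=(1+o(1))\rho .$$
Let $\Xi_j\in\{0,1\}^{d_0\times n_j}$ have independent rows, each uniform among the vectors with $p_jn_j$ ones. Put
$$\bar\Xi_j=\Xi_j-p_j\mathbf 1\mathbf 1^{\mathsf T},\qquad R_j=\frac{\bar\Xi_j}{\max\{\|\bar\Xi_j\|,\sqrt{d_0p_j}\}},\qquad R=\operatorname{diag}(R_1,\dots,R_r).$$
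Then $\|R\|\le1$. With $G$ a fresh standard Gaussian $m\times d$ matrix, output $R$ and
$$B=YR^{\mathsf T}+G\,(I-RR^{\mathsf T})^{1/2}.$$
By (3), property (i) holds with
$$\Sigma=I+W(\Psi'-I)W^{\mathsf T},\qquad W=RV .$$
It remains to show that $\Sigma$ is a spike.

*The normalization.* Each row of $\bar\Xi_j$ is centered, has squared norm at most $p_jn_j$, and has covariance at most $p_jI$. The matrix Chernoff inequality [20] gives
$$\Pr\big(\|\bar\Xi_j\|^2\ge(1+q^{-1/4})\,d_0p_j\big)\le n_j\exp\Big(-\frac{q^{-1/2}d_0}{3n_j}\Big)=o(1).$$
Write $\chi=\Xi_j\mathbf 1_{K_j}$. Since $d_0\rho=k/r$, with probability $1-o(1)$,
$$R_jv_j=(1+o(1))\sqrt{r/k}\;(\chi-\rho_j\mathbf 1).$$

*The entries of $\chi$.* They are i.i.d. hypergeometric variables with mean $\rho_j$, and $\mathbb E\binom{\chi_1}l\le\rho_j^l/l!$ for all $l$. Let $S_j$ be the support of $\chi$. Each of the following holds with probability $1-o(1)$.

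- $|S_j|=(1+o(1))k/r$, because $\rho_j-\rho_j^2\le\Pr(\chi_1\ge1)\le\rho_j$.
- $\|\chi-\rho_j\mathbf 1-\mathbf 1_{S_j}\|^2=o(k)$, because its expectation is at most $4d_0\rho_j^2$.
- $\|\chi\|_\infty\le2b+1$, because $d_0\le q^{(2b+1)(r+1)}$ and so $d_0\rho_j^{2b+2}\to0$.

Consequently,
$$\big\|R_jv_j-\sqrt{r/k}\,\mathbf 1_{S_j}\big\|=o(1),\qquad \|R_jv_j\|=1-o(1),\qquad \|R_jv_j\|_\infty\le(2b+2)\sqrt{r/k}. \tag{4}$$

Regard the $S_j$ as disjoint subsets of $[d]$. Choose a $k$-set $S$ that differs from their union in $o(k)$ elements. Then $\|W\mathbf 1/\sqrt r-\mathbf 1_S/\sqrt k\|=o(1)$. Since $\|W\|\le1$, Lemma 5 gives
$$\|\Sigma-\Sigma^0\|_F\le\|\Delta\|_F+o(1)\le\delta .$$
The columns of $W$ have disjoint supports. So by (4), every entry of $\Sigma-I$ has absolute value at most
$$\frac2{\eta r}\cdot(2b+2)^2\,\frac rk=\frac Mk .$$
Thus $\Sigma$ is a $(\delta,M)$-spike on $S$.

### 3.6 Step 4: extracting clique vertices

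Split $z$ into blocks $z_1,\dots,z_r$, and compute $\hat v_j=\sqrt{r/k}\,R_j^{\mathsf T}z_j$. For each $j$, output the vertices in the first part of level $j$ whose slice of the tensor $\hat v_j$ has norm greater than $\frac12\kappa^{-1/2}$.

Suppose $\|z-\mathbf 1_S\|\le\sqrt k/10$. Then some $j$ satisfies $\|z_j-\mathbf 1_{S_j}\|\le(\frac1{10}+o(1))\sqrt{k/r}$. Since $0\preceq R_j^{\mathsf T}R_j\preceq I$,
$$\|v_j-R_j^{\mathsf T}R_jv_j\|^2\le1-\|R_jv_j\|^2=o(1).$$
Together with (4), this gives $\|\hat v_j-v_j\|\le\frac1{10}+o(1)$.

The slice of $v_j$ at a vertex has norm $(1+o(1))\kappa^{-1/2}$ if the vertex is in $K$, and is zero otherwise. So each misclassified vertex contributes at least $(1-o(1))/(4\kappa)$ to $\|\hat v_j-v_j\|^2$. At most $(0.04+o(1))\kappa$ vertices are therefore misclassified, which proves (ii). ∎

## 4. Hiding a spike: proof of Proposition 4

We use a second moment argument truncated on every subset of columns, in the spirit of [17]. Throughout, $\beta\le1$ and $0<\delta\le\eta/2$ are fixed.

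The rows of $X$ are independent $\mathcal N(0,\Omega)$ vectors, where $\Omega=\Sigma+\frac\lambda k\mathbf 1\mathbf 1^{\mathsf T}$. Put $\Omega^0=\Sigma^0+\frac\lambda k\mathbf 1\mathbf 1^{\mathsf T}$.

For $J\subseteq[d]$, write $s=|J|/k$. Let $X_J$ denote the columns in $J$, and $\Omega_J$ the corresponding principal submatrix. Let $\Lambda_J$ be the density of $X_J$ with respect to the standard Gaussian law. Define
$$F(\Omega)=\operatorname{tr}(\Omega-I)-\log\det\Omega,$$
so that $\mathbb E\log\Lambda_J(X_J)=\frac m2F(\Omega_J)$.

### 4.1 The source of the constants

**Lemma 6.** *If $\lambda=1/e$, then $F(\Omega_J^0)\le s/e$ for all $J$. If $\lambda=1-\eta$, then $F(\Omega^0_J)\le s-1$ for all $J\supseteq S$.*

*Proof.* Put $\psi=1-\eta$ and $s'=|J\cap S|/k\le\min\{s,1\}$. The determinant formula for a rank-two perturbation gives
$$\det\Omega_J^0=(1+\lambda s)(1-\psi s')+\lambda\psi s'^2\ \ge\ 1+(\lambda-\psi)s',$$
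where the inequality comes from replacing $s$ by $s'$. Hence
$$F(\Omega_J^0)\le\lambda s-\psi s'-\log\big(1+(\lambda-\psi)s'\big).$$
Taking $\lambda=\psi$ and $s'=1$ gives the second claim.

For the first claim, convexity and the bound $e^{-\psi}+\psi\le1+1/e$ give
$$e^{-\psi s'}\le1+(e^{-\psi}-1)s'\le1+(1/e-\psi)s' .$$
So the last two terms in the bound on $F$ have a nonpositive sum. ∎

### 4.2 Truncation

**Lemma 7.** *There is $C_0$, depending only on $\eta$ and $c$, such that with probability $1-o(1)$, simultaneously for all $J\subseteq[d]$,*
$$\log\Lambda_J(X_J)\le h(J):=\frac m2F(\Omega_J^0)+C_0\,m\,(\sqrt\beta\,s+\delta). \tag{5}$$

*Proof.* Constants $C$ below depend only on $\eta$ and $c$.

*Deterministic bounds.* We have $\Omega^0_J\succeq\eta I$. The matrix $\Omega_J^0-I$ has rank at most $2$ and Frobenius norm at most $2s$. In particular, $\|I-(\Omega_J^0)^{-1}\|_F\le\sqrt2/\eta$.

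Every $\Omega'$ on the segment from $\Omega_J^0$ to $\Omega_J$ satisfies $\Omega'\succeq\frac\eta2I$, and
$$\|\Omega'^{-1}-(\Omega_J^0)^{-1}\|_F\le2\delta/\eta^2\le1/\eta .$$
So the gradient $\nabla F(\Omega')=I-\Omega'^{-1}$ has Frobenius norm at most $3/\eta$. It follows that
$$F(\Omega_J)\le F(\Omega_J^0)+3\delta/\eta. \tag{6}$$
Let $Q=I-\Omega_J^{-1}=\Omega_J^{-1}(\Omega_J-I)$. The same bounds give
$$\|Q\|_F\le\tfrac4\eta\min\{1,s+\delta\}\le\tfrac4\eta\min\{1,\sqrt{s+\delta}\}. \tag{7}$$

*Fluctuations.* We have $2\log\Lambda_J(X_J)=\operatorname{tr}(QX_J^{\mathsf T}X_J)-m\log\det\Omega_J$. Substituting the definition of $X$ gives
$$2\log\Lambda_J(X_J)=mF(\Omega_J)+E_1+E_2+E_3,$$
where
$$E_1=\operatorname{tr}\big(Q(B_J^{\mathsf T}B_J-m\Sigma_J)\big),\qquad E_2=2\sqrt{\lambda/k}\;g^{\mathsf T}B_JQ\mathbf 1,\qquad E_3=\tfrac\lambda k(\|g\|^2-m)\,\mathbf 1^{\mathsf T}Q\mathbf 1 .$$

With probability $1-o(1)$, $\big|\|g\|^2-m\big|\le m^{2/3}$. Condition on such a $g$. Then $E_3\le Csm^{2/3}$ for every $J$.

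Let $u=2k+\beta L|J|$. Since $\|\Sigma\|\le2$, the Hanson–Wright inequality and the Gaussian tail bound show that, with probability at least $1-2e^{-u}$,
$$E_1\le C\|Q\|_F(\sqrt{mu}+u)\qquad\text{and}\qquad E_2\le C\sqrt{msu}.$$
As $k=o(m)$, we have $u\le C\beta m(s+\delta)$ for large $N$. Using (7), we obtain
$$E_1+E_2+E_3\le C\sqrt\beta\,m(s+\delta).$$
Together with (6), this gives (5).

The failure probabilities sum over all $J$ to
$$2e^{-2k}(1+e^{-\beta L})^d\le2e^{-k},$$
because $d\le ke^{\beta L}$. ∎

### 4.3 Overlaps

For $\omega=(\pi,\sigma)$, let $X^\omega$ be the matrix whose $i$th column is $\sigma_i$ times column $\pi(i)$ of $A$. Given $\omega$, the density of $A$ with respect to $\mathbb G$ is $\Lambda_{[d]}(X^\omega)$.

Let $\mathcal E$ be the set of matrices satisfying (5) for all $J$, and define
$$f_\omega(A)=\Lambda_{[d]}(X^\omega)\,\mathbf 1\{X^\omega\in\mathcal E\},\qquad \Phi(\omega,\omega')=\mathbb E_{\mathbb G}[f_\omega f_{\omega'}].$$
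By Lemma 7, $\mathbb E_{\mathbb G}f_\omega=1-o(1)$.

Let $J$ and $J'$ be the preimages under $\pi$ and $\pi'$ of the columns used by both injections. Keep only the constraint (5) for $J$ in $f_\omega$, and drop all constraints in $f_{\omega'}$. Integrating out the columns that are not shared gives
$$\Phi\le\mathbb E_{\mathbb G}\Big[\Lambda_J(X_J^\omega)\,\mathbf 1\{\Lambda_J(X^\omega_J)\le e^{h(J)}\}\,\Lambda_{J'}(X_{J'}^{\omega'})\Big]\le e^{h(J)}. \tag{8}$$
We will also use
$$d^2/N\le k\,e^{-(1-2\beta)L}. \tag{9}$$

### 4.4 Proof of part (a)

Since $c<2e$, we can choose $\beta\le1/8$ with
$$c\Big(\frac1{2e}+C_0\sqrt\beta\Big)\le1-5\beta .$$
Given $M$, put $M_1=M+1$. Choose $s_0>0$ with $M_1s_0\le1/2$ and $cM_1^2s_0\le1/4$. Then choose $\delta\le\min\{\eta/2,\ \beta s_0/(cC_0)\}$.

Let $\omega,\omega'$ be independent, and let $j=|J|$ be the number of shared columns. We show that $\mathbb E\,\Phi\le1+o(1)$.

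*A second bound on $\Phi$, for $j\le s_0k$.* Let $U=\Omega_J-I$ and $U'=\Omega_{J'}-I$, both indexed by the shared columns. Their entries are at most $M_1/k$ in absolute value, so their Frobenius norms are at most $1/2$.

For each shared column, multiply the two signs assigned to it. Given $\pi$ and $\pi'$, these products form a uniform vector $\xi\in\{\pm1\}^j$. Put $D=\operatorname{diag}(\xi)$ and $Z=UDU'D$.

Dropping the indicator in (8) leaves a Gaussian integral, which equals $\det(I-Z)^{-m/2}$. Since $\|Z\|_F\le1/4$ and $|\operatorname{tr}Z^p|\le\|Z\|_F^p$ for $p\ge2$,
$$-\log\det(I-Z)\le\operatorname{tr}Z+\|Z\|_F^2=\operatorname{tr}(UDU'D)+\operatorname{tr}(U^2DU'^2D).$$
Writing $\circ$ for the entrywise product, we conclude that
$$\Phi\le\exp(\xi^{\mathsf T}H\xi),\qquad H=\tfrac m2\,(U\circ U'+U^2\circ U'^2). \tag{10}$$
Every entry of $H$ has absolute value at most $mM_1^2/k^2\le cM_1^2L/k$.

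*Small overlaps, $j\le k/L^2$.* Here $|\operatorname{tr}H|$ and $\|H\|_F$ are at most $cM_1^2/L$. By Bonami's hypercontractive inequality, the centered variable $\xi^{\mathsf T}H\xi-\operatorname{tr}H$ has $p$th moment norm at most $p\sqrt2\|H\|_F$ for $p\ge2$. Therefore
$$\mathbb E_\xi\, e^{\xi^{\mathsf T}H\xi}\le e^{\operatorname{tr}H}\Big(1+\sum_{p\ge2}(e\sqrt2\|H\|_F)^p\Big)=1+o(1).$$
These overlaps contribute at most $1+o(1)$ to $\mathbb E\,\Phi$.

*Larger overlaps, $j>k/L^2$.* By (9), the probability of overlap $j$ is at most
$$\binom dj\Big(\frac dN\Big)^j\le\Big(\frac{ed^2}{jN}\Big)^j\le\big(eL^2e^{-(1-2\beta)L}\big)^j\le e^{-(1-3\beta)Lj}.$$
If $j\le s_0k$, then (10) gives
$$\log\Phi\le cM_1^2s_0\,Lj\le(1-4\beta)Lj .$$
If $j>s_0k$, then (8) and Lemma 6 give
$$\log\Phi\le cLj\Big(\frac1{2e}+C_0\sqrt\beta+\frac{C_0\delta}{s_0}\Big)\le(1-4\beta)Lj .$$
These overlaps contribute at most $\sum_{j\ge1}e^{-\beta Lj}=o(1)$.

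*Conclusion.* Let $f=\mathbb E_\omega f_\omega$. Then $\mathbb E_{\mathbb G}f=1-o(1)$ and $\mathbb E_{\mathbb G}f^2=\mathbb E\,\Phi\le1+o(1)$. Hence $\mathbb E_{\mathbb G}|f-1|=o(1)$. The true density of $A$ is at least $f$ and has integral $1$, so it is also within $o(1)$ of $1$ in $L^1(\mathbb G)$. ∎

### 4.5 Proof of part (b)

Since $c<2$, we can choose $\beta$ and $\delta\le\eta/2$ with
$$c\big(\tfrac12+C_0\sqrt\beta\big)\le1-2\beta,\qquad C_0(\sqrt\beta+\delta)\le\gamma/2 .$$
Condition on the restrictions of $\pi$ and $\sigma$ to $S$. This fixes $x$. Let $f$ be the conditional average of $f_\omega$.

For two conditionally independent copies $\omega,\omega'$, we have $J\supseteq S$. Put $j=|J\setminus S|$. By Lemma 6,
$$h(J)\le\frac{mj}{2k}+C_0m\Big(\sqrt\beta\,\big(1+\tfrac jk\big)+\delta\Big)\le(1-2\beta)Lj+\frac{\gamma m}2 .$$
Each value of $j$ has probability at most
$$\binom{d-k}j\Big(\frac{d-k}{N-k}\Big)^j\le\frac{(d^2/N)^j}{j!}.$$
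By (8) and (9),
$$\mathbb E_{\mathbb G}f^2\le e^{\gamma m/2}\sum_{j\ge0}\frac{k^j}{j!}=e^{\gamma m/2+k}.$$
The Cauchy–Schwarz inequality and $k=o(m)$ now give
$$\Pr(A\in\mathcal B_x)\le\Pr(X\notin\mathcal E)+\big(e^{-\gamma m}\,e^{\gamma m/2+k}\big)^{1/2}=o(1).\qquad∎$$

This completes the proof of Theorem 1.

## 5. The matching upper bounds

The following lemma applies Gordon's comparison inequality to exponential moments, as in Stojnic [18].

**Lemma 8.** *Let $\mathcal K$ be a compact subset of the unit sphere of $\mathbb R^N$, with Gaussian width $w=\mathbb E\max_{h\in\mathcal K}\langle g',h\rangle$. Let $\alpha>0$ and $0<\lambda<1$ satisfy $w+\alpha\sqrt m\le\sqrt{\lambda m}$. Then for $A\sim\mathbb G$ and large $m$,*
$$\Pr\Big(\min_{h\in\mathcal K}\|Ah\|\le\alpha\sqrt m\Big)\le2\,(\lambda e^{1-\lambda})^{m/2}.$$

*Proof.* Let $\zeta\in\mathbb R$, $g\in\mathbb R^m$ and $g'\in\mathbb R^N$ be standard Gaussian, independent of each other and of $A$. Gordon's inequality [11] states that $\min_{\mathcal K}\|Ah\|+\zeta$ stochastically dominates $\|g\|-\max_{\mathcal K}\langle g',h\rangle$.

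For $u>0$, Gaussian concentration gives $\mathbb E\,e^{u\max\langle g',h\rangle}\le e^{uw+u^2/2}$. The factor $e^{u^2/2}$ cancels against $\mathbb E\,e^{-u\zeta}$, so
$$\mathbb E\,e^{-u\min\|Ah\|}\le e^{uw}\,\mathbb E\,e^{-u\|g\|}.$$

Put $v=\sqrt{\lambda m}$ and $u=m/v-v>0$. In the density of $\|g\|$, use the bound $e^{-x^2/2}\le e^{v^2/2-vx}$. By Markov's inequality and Stirling's formula, the probability in question is at most
$$e^{uv}\,\mathbb E\,e^{-u\|g\|}\le\frac{e^{uv+v^2/2}\,\Gamma(m)}{(u+v)^m\,2^{m/2-1}\,\Gamma(m/2)}=(\sqrt2+o(1))\,(\lambda e^{1-\lambda})^{m/2}.\qquad∎$$

**Proof of Theorem 2.** Let $x$ be any real vector supported on a $k$-set $S$, with $\|y-Ax\|\le\varepsilon\sqrt{mk}$. Let $h=\hat x-x$ be the error of a minimizer. Then $\|Ah\|\le2\varepsilon\sqrt{mk}$. It suffices to show that $\|Ah\|\ge\alpha\sqrt m\,\|h\|$ for a constant $\alpha>0$, and then to take $\varepsilon=\alpha/20$.

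(a) Minimality gives $\|h_{S^c}\|_1\le\|h_S\|_1\le\sqrt k\|h\|$. So we apply Lemma 8 to
$$\mathcal K_S=\{h:\|h\|=1,\ \|h_{S^c}\|_1\le\sqrt k\}.$$
For $h\in\mathcal K_S$,
$$\langle g',h\rangle\le\|g'_S\|+\sqrt{2kL}+\big\|(|g'|-\sqrt{2L})_+\big\| .$$
The last norm has mean square at most $Ne^{-L}=k$. Hence
$$w\le\sqrt{2kL}+2\sqrt k=\big(\sqrt{2/c}+o(1)\big)\sqrt m .$$

If $c>2$, Lemma 8 applies with any $\lambda\in(2/c,1)$ and a small enough $\alpha$. This gives the pointwise guarantee.

As $\lambda\downarrow2/c$, the exponent in the failure probability, divided by $kL$, tends to
$$\frac c2\Big(\frac2c-1-\log\frac2c\Big)=1+\frac c2\log\frac c{2e}.$$
This exceeds $1$ when $c>2e$. A union bound over the $\binom Nk\le e^{k(L+1)}$ supports then gives the uniform guarantee.

(b) Since $P_k(x)=0$, every minimizer is $k$-sparse, and $h$ is $2k$-sparse. The unit sphere on a given set of $2k$ coordinates has width at most $\sqrt{2k}=o(\sqrt m)$. There are at most $e^{2k(L+1)}$ such sets.

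Choose $\lambda$ so small that $\frac c2(\lambda-1-\log\lambda)>3$, and take $\alpha=\sqrt\lambda/2$. By Lemma 8, the total failure probability is $e^{-\Omega(m)}$. ∎

## 6. Scope

Some hardness assumption is unavoidable in Theorem 1, because finding a ternary sparse vector that fits the data is an NP search problem. Our reduction needs hypergraphs of large constant uniformity. Whether planted clique in graphs suffices remains open.

Some noise is also necessary for ternary signals, because lattice reduction recovers integer vectors from very few noiseless measurements [10]. Theorem 1 allows any fixed noise level, but it does not address noiseless recovery of arbitrary real vectors.

Part (b) applies to decoders with exponentially small failure probability, as $\ell_1$ has. It does not exclude a pointwise decoder whose failure probability decays more slowly. Finally, the theorem does not cover the regime in which $k$ is proportional to $N$.
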